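\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\hA}{\hat A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
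\newcommand{\bP}{\mathbf P}
\newcommand{\sR}{\mathsf R}
\newcommand{\sK}{\mathsf K}
\newcommand{\sJ}{\mathsf J}
\newcommand{\inc}{\mathord{\vartriangle}}

\title{A strong Onsager-type theorem for ideal MHD}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{ideal magnetohydrodynamics; Onsager conjecture; local energy inequality}

\begin{document}

\begin{abstract}
For every $\gamma<1/3$ and every smooth function $d$, we construct a weak solution $v,B\in C^\gamma(\T^3\times[0,T])$ of the ideal magnetohydrodynamic equations whose local energy dissipation is exactly $d$. The magnetic field vanishes nowhere and has non-zero helicity. The choice $d>0$ gives solutions which satisfy the local energy inequality strictly, and the exponent $1/3$ cannot be improved. The proof combines the linear decoupling method of \cite{GR,DGR} with a new step, in which pseudo-Alfv\'en waves store and release energy locally.
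\end{abstract}

\maketitle

\section{Introduction}

The equations of ideal magnetohydrodynamics (MHD) on $\T^3=\R^3/(2\pi\Z)^3$ read
\begin{equation}\label{mhd}
\begin{cases}
\pa_tv+\div(v\otimes v-B\otimes B)+\na p=0,\\
\pa_tB+\div(B\otimes v-v\otimes B)=0,\\
\div v=\div B=0.
\end{cases}
\end{equation}
Here $v$ is the velocity of a perfectly conducting fluid, $B$ is the magnetic field, and $p$ is the total pressure. Smooth solutions conserve the energy $\frac12\int|v|^2+|B|^2$, the cross helicity $\int v\cdot B$ and, when $B$ has zero mean, the magnetic helicity $\int B\cdot\curl^{-1}B$. The first of these laws is local. Multiplying the two evolution equations by $v$ and $B$ shows that the \emph{local dissipation}
\begin{equation}\label{defect}
\mathcal D[v,B]:=-\pa_t\frac{|v|^2+|B|^2}{2}-\div\Big(\Big(\frac{|v|^2+|B|^2}{2}+p\Big)v-(v\cdot B)B\Big)
\end{equation}
vanishes for every smooth solution.

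For weak solutions, $\mathcal D$ is a distribution, the analogue of the one studied by Duchon and Robert \cite{DR} for the Euler equations. A strong $L^3$ limit of suitable solutions of the viscous and resistive system satisfies the \emph{local energy inequality} $\mathcal D\ge0$. A weak solution which violates it is therefore not a candidate for describing turbulence in the ideal limit.

Solutions of class $C^\gamma$ conserve the energy if $\gamma>1/3$, while the magnetic helicity is conserved by all continuous solutions \cite{CKS,KL}. Buckmaster and Vicol \cite{BV} conjectured that the exponent $1/3$ is sharp. Adding the admissibility requirement which Isett \cite{Is22} proposed for the Euler equations gives the following problem.

\begin{conj}[Strong Onsager conjecture for ideal MHD]\label{conj}
For every $\gamma<1/3$, the system \eqref{mhd} has weak solutions of class $C^\gamma$ with non-zero magnetic helicity which satisfy the local energy inequality and whose energy strictly decreases.
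\end{conj}

For the Euler equations, the Nash iteration of De Lellis and Sz\'ekelyhidi \cite{DS} led to a proof of Onsager's conjecture \cite{Is18,BDSV}. H\"older continuous flows satisfying the local energy inequality were constructed by Isett \cite{Is22} for $\gamma<1/15$ and by De Lellis and Kwon \cite{DK} for $\gamma<1/7$. Giri, Kwon and Novack \cite{GKN} reached $1/3$ on the $L^3$ scale.

For \eqref{mhd}, non-conservative weak solutions were found in the energy class in \cite{BBV} and in $L^\infty$ in \cite{FLS21,FLS24}. The $C^{1/3-}$ solutions of \cite{MNY} are independent of one coordinate and have zero magnetic helicity. Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP} obtained $C^{1/200}$ solutions with non-zero magnetic helicity and decreasing total energy. Giardi and Sz\'ekelyhidi proved non-conservation of energy and cross helicity, with non-zero magnetic helicity, first for $\gamma<1/5$ \cite{GS1} and then for $\gamma<1/3$ \cite{GS2}. These H\"older results concern the total energy. To our knowledge, Conjecture \ref{conj} was not known for any $\gamma>0$.

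We prove Conjecture \ref{conj} here. A magnetic field forces the wave vectors of the perturbations into the plane orthogonal to $B$, so waves with different directions cannot be separated in space. Giri and Radu \cite{GR}, for the 2D Euler equations, and Dai, Giri and Radu \cite{DGR}, for SQG, overcame the same obstruction by separating the waves in time and absorbing the resulting oscillating stress in the linearized equation. This idea is our starting point. It conflicts with the local energy inequality, because each wave has to be switched on and off at a fixed place. We resolve the conflict by taking the energy from a second family of waves, which produces almost no stress.

\subsection{Notion of weak solutions and the main result}

\begin{defn}
A pair $v,B\in C^0(\T^3\times[0,T];\R^3)$ is a weak solution if \eqref{mhd} holds in distributions on $\T^3\times(0,T)$ with $p=-\Delta^{-1}\div\div(v\otimes v-B\otimes B)$. Its local dissipation is the distribution \eqref{defect}.
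\end{defn}

\begin{thm}[Main Theorem]\label{thm.main}
Let $0<\gamma<1/3$, $T>0$ and $d\in C^\infty(\T^3\times[0,T])$. There is a weak solution $v,B\in C^\gamma(\T^3\times[0,T])$ of \eqref{mhd} with
\[\mathcal D[v,B]=d.\]
The field $B$ has zero mean, vanishes nowhere and has non-zero magnetic helicity. The cross helicity is not conserved.
\end{thm}

The choice $d=1$ proves Conjecture \ref{conj}. The choice $d=0$ shows that local conservation of energy does not imply conservation of cross helicity. By \cite{CKS}, the theorem is false for $\gamma>1/3$. The same construction shows that the local energy inequality does not restore uniqueness.

\begin{thm}\label{thm.near}
Let $(\bar v,\bar B)$ be a real-analytic solution of \eqref{mhd} on an open time interval containing $[0,T]$, and suppose that $\bar B$ vanishes nowhere. Given $0<\gamma<1/3$ and $\eta>0$, there is $\eta'>0$ with the following property. Every $d\in C_c^\infty(\T^3\times\R)$ with $\|d\|_{C^{20}}\le\eta'$ is the local dissipation of a weak solution $(v,B)$ with
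\[\|(v,B)-(\bar v,\bar B)\|_{C^\gamma(\T^3\times[0,T])}\le\eta.\]
The solutions associated with those $d$ which vanish for $t\le T/2$ all coincide for $t\le T/4$. In particular, infinitely many of them share their initial datum and satisfy the local energy inequality.
\end{thm}

Besides the temporal decoupling of \cite{GR,DGR}, which has a precursor in \cite{CL}, we use several earlier ideas. We keep the induction equation exact by pushing the fields forward, as in \cite{EPP}. We generate the diffeomorphisms by displacement fields and use charts adapted to both Alfv\'en derivatives, as in \cite{GS1}. We relax the energy balance and cancel its current by cubic interactions, as in \cite{Is22,DK}. Averaging over a phase is classical in wave theory \cite{AM}, and the finite iteration on low-frequency errors goes back to K\"all\'en \cite{Ka}.

The new ingredients are the energy store of section \ref{sec.alfven}, the use of travelling waves to pass the energy errors to that store, and the symmetrization in Lemma \ref{lem.sym}. We also propagate Gevrey bounds on all derivatives, so that the fields never have to be mollified.

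\subsection{Further questions}
We prescribe the dissipation of the total energy. Each of the two Els\"asser energies has its own local balance, and it would be natural to prescribe both dissipations. Our argument transfers errors from one balance to the other and does not achieve this. It also leaves open the endpoint $\gamma=1/3$, magnetic fields with zeros, and the question of whether any of these solutions is an ideal limit.

\subsection{Outline of the paper}
Section \ref{sec.prelim} contains estimates for singular integrals and an energy identity for deformed fields. In section \ref{sec.induct} we state the inductive proposition, deduce both theorems, and describe the scheme informally. The proposition is proved in sections \ref{sec.nn} and \ref{sec.alfven}. The appendices contain the Gevrey calculus and two standard tools.

\section{Preliminary analysis}\label{sec.prelim}

We write $(\na u)^{ij}=\pa_ju^i$, $(\div S)^i=\pa_jS^{ij}$, $S:S'=S^{ij}S'^{ij}$, $a\wedge b=a\otimes b-b\otimes a$ and $a\odot b=\frac12(a\otimes b+b\otimes a)$. The operators $\na$, $\div$, $\curl$ and $\Delta$ act on $x$ only, and $\Delta^{-1}$ discards the mean. The tensor
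\[\cR u=\Delta^{-1}\big(\na u+\na u^T-(\div u)\Id\big)\]
is symmetric, and $\div\cR u=u$ when $u$ has zero mean.

Set $z^\pm=v\pm B$ and $A^\pm=\pa_t+z^\pm\cdot\na$, so that $B\cdot\na=\frac12(A^+-A^-)$. For divergence-free fields, the induction equation says that $[A^+,A^-]=0$. In that case
\[F:=\pa_tv+v\cdot\na v-B\cdot\na B=A^+z^-=A^-z^+.\]
A sum $\sum_\pm$ runs over both choices of sign.

\subsection{Gevrey bounds}
A \emph{frame} is a finite family $X=(X_i)$ of vector fields. We write $g=O_X(a)$ if
\[|X_{i_1}\cdots X_{i_N}g|\le a\,C^{N+1}(N!)^2\qquad\text{for all $N\ge0$ and all $i_1,\dots,i_N$.}\]
The constant $C$ in a conclusion depends only on the constants in the hypotheses. By Lemma \ref{lem.calc}, such bounds are stable under products, frame derivatives, changes of frame and compositions. We use this without comment. All cut-off functions are taken in the Gevrey class of order $2$.

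\begin{defn}
Let $\la\ge3$, $\la^{-1}\le h\le1$ and $\tau=(\la h)^{-1}$. A pair of smooth divergence-free fields $z^\pm$ on $\T^3\times\R$ with $[A^+,A^-]=0$ is \emph{regular at scale $(\la,h)$} if
\[|z^\pm|\lesssim1,\qquad|B|\gtrsim1,\qquad X_iz^\pm=O_X(h),\qquad|z^\pm(x,t)-z^\pm(y,t)|\lesssim h(\la|x-y|)^{1/2},\]
where $X=(\la^{-1}\pa_1,\la^{-1}\pa_2,\la^{-1}\pa_3,\tau A^+,\tau A^-)$.
\end{defn}

Fix such a pair for the rest of this section, and put $L=\log\la$. We allow functions to depend on two further variables $s\in\R/\Z$ and $\theta\in\R/2\pi\Z$. The symbol $O$ refers to the frame $(X,\pa_s,\pa_\theta)$. Thus $z^\pm=O(1)$, $\na z^\pm=O(\tau^{-1})$ and $A^\pm v=O(h/\tau)$, and the frame is closed in the sense of appendix \ref{app.gevrey}. We denote the mean in $\theta$ by $\av g$ and the mean in $s$ by $\overline g$. The operators $\pa_\theta^{-1}$ and $\pa_s^{-1}$ remove the mean and return the primitive with zero mean. Given constants $\mu,\omega\ge0$, let
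\[\hA^\pm=A^\pm+\mu\pa_s+\omega\pa_\theta.\]

A \emph{vertical} field is one of the form $Y=y\cdot\na+y^\theta\pa_\theta$. We write $Y\in\cV(a)$ if $y=O(a/\la)$ and $y^\theta=O(a)$. Suppose that $Y\in\cV(\eta)$ with $\eta\lesssim1$, that $V\in\cV(a)$, and that $|\sigma|\le1$. Lemma \ref{lem.flow} then gives
\begin{equation}\label{push}
e^{\sigma Y}_*V-V\in\cV(\eta a),\qquad\text{and}\qquad g\circ e^{\sigma Y}-g=O(a')\quad\text{whenever }Yg=O(a').
\end{equation}
We also use the identity
\begin{equation}\label{duhamel}
e^{\sigma Y}_*(\hA^\pm+V)=\hA^\pm+e^{\sigma Y}_*V+\int_0^\sigma e^{\sigma'Y}_*[\hA^\pm,Y]\,d\sigma'.
\end{equation}

\subsection{Singular integrals}
Let $\ell$ range over the numbers $2^j\la^{-1}\le1$ with $j\ge0$, and put $h_\ell=h(\la\ell)^{1/2}$.

\begin{lem}\label{lem.cz}
There are convolution operators $T_\ell$ with $\na\Delta^{-1}=\sum_\ell T_\ell$ such that $g=O(a)$ implies $\na^jT_\ell g=O(\ell^{1-j}a)$ for $j=0,1,2$. In particular, $\na\Delta^{-1}g=O(a)$ and $\na^2\Delta^{-1}g=O(La)$. Moreover, there are fields $z_\ell^\pm$ with $z^\pm-z_\ell^\pm=O(h_\ell)$ and $\na z_\ell^\pm=O(h_\ell/\ell)$.
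\end{lem}

\begin{proof}
Let $k$ be a kernel on $\T^3\setminus\{0\}$ with
\[|\na^Nk(y)|\le C^{N+1}(N!)^2|y|^{-N}k_0(y),\qquad k_0\in L^1.\]
We claim that $k*g=O(a\|k_0\|_{L^1})$. By truncation we may assume that $k$ vanishes near $0$. On functions of $(x,y,t,s,\theta)$, consider the doubled frame $\tilde X$ consisting of
\[\la^{-1}(\pa_{x_i}+\pa_{y_i}),\qquad\tau\big(\pa_t+z^\pm(x,t)\cdot\na_x+z^\pm(y,t)\cdot\na_y\big),\qquad\pa_s,\qquad\pa_\theta.\]
Since $\div z^\pm=0$, a frame derivative of $\int G(x,y)\,dy$ is the integral of the corresponding doubled derivative of $G$. Fix a point with $|x-y|=r$. For a word $X_{\mathbf i}$ of length $N$,
\[\tau|X_{\mathbf i}z^\pm(x)-X_{\mathbf i}z^\pm(y)|\le\tau r\sup|\na X_{\mathbf i}z^\pm|\le r\,C^{N+1}(N!)^2.\]
Hence $\tilde X_i((x-y)/r)=O_{\tilde X}(1)$ at that point, and Lemma \ref{lem.calc}(iii) gives $k(x-y)=O_{\tilde X}(k_0(x-y))$ there. Multiplying by $g(y)$ and integrating proves the claim.

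The gradient of the periodic Green function is such a kernel, with $k_0=|y|^{-2}$. Cut it into a piece supported in $|y|\lesssim\la^{-1}$ and pieces supported where $|y|\sim\ell$. This defines $T_\ell$. For the first piece we let the derivatives $\na^j$ fall on $g$, and for the others on the kernel.

Finally, let $z_\ell^\pm$ be a spatial mollification at scale $\ell$. Both $z^\pm-z_\ell^\pm$ and $\ell\na z_\ell^\pm$ have the form $\int k(x-y)(z^\pm(x)-z^\pm(y))\,dy$ with $k_0=\ell^{-3}\mathbf 1_{|y|\le\ell}$. Regularity gives $z^\pm(x)-z^\pm(y)=O_{\tilde X}(h_\ell)$ for $|x-y|\le\ell$, and the same argument applies.
\end{proof}

\subsection{A symmetric stress for the linearized equation}
Let $\bP=(P^+,P^-)$ be a pair of antisymmetric matrix fields independent of $\theta$, and put $P=\frac12(P^++P^-)$. For an antisymmetric $Z$ define
\[\cL_\pm Z=\hA^\pm Z-(\na z^\pm)Z-Z(\na z^\pm)^T.\]
This is the Lie derivative of a bivector along $\hA^\pm$. Thus $\cL_+$ and $\cL_-$ commute, they obey the Leibniz rule on wedge products, and $\div\cL_\pm Z=[\hA^\pm,\div Z]$.

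\begin{lem}\label{lem.sym}
There are linear operators $\cS$, $\cK^\pm$ and $\cJ$, commuting with translations in $s$, such that $\cS(\bP)$ is symmetric and
\begin{gather}
\div\cS(\bP)=\tfrac12\sum_\pm\big(\hA^\mp\div P^\pm+(\div P^\pm)\cdot\na z^\mp\big),\label{sym1}\\
\na v:\cS(\bP)+\na F:P-\tfrac12\na B:(\cL_+P^--\cL_-P^+)=\sum_\pm\hA^\mp\cK^\pm(\bP)+\div\cJ(\bP).\label{sym2}
\end{gather}
If $\bP=O(a)$, then
\[\cS(\bP)=\mu\pa_s\cR\div P+O(L^2a/\tau),\qquad\cK^\pm(\bP)=O(La/\tau),\qquad\cJ(\bP)=O(L^2ha/\tau).\]
\end{lem}

\begin{proof}
For a matrix field $G$ and a vector field $u$, direct calculation gives
\begin{align}
\hA^\pm\div G&=\div\big(\hA^\pm G-G(\na z^\pm)^T\big),\label{id1}\\
\hA^\pm(\na u:G)&=\na(\hA^\pm u):G+\na u:\big(\hA^\pm G-G(\na z^\pm)^T\big).\label{id2}
\end{align}
Define
\[\cS_0=\tfrac12\sum_\pm\big(\hA^\mp P^\pm-P^\pm(\na z^\mp)^T+(\na z^\mp)P^\pm\big)=\tfrac12\sum_\pm\big(\cL_\mp P^\pm+2(\na z^\mp)P^\pm\big).\]
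By \eqref{id1} and antisymmetry, $\cS_0$ satisfies \eqref{sym1}. By \eqref{id2},
\[\hA^\mp(\na z^\pm:P^\pm)=\na F:P^\pm+\na z^\pm:\big(\cL_\mp P^\pm+(\na z^\mp)P^\pm\big).\]
We have $v=z^\pm\mp B$, $2v=z^++z^-$ and $\na z^\mp:((\na z^\mp)P^\pm)=0$. It follows that $\cS_0$ satisfies \eqref{sym2} with $\cK^\pm=\frac12\na z^\pm:P^\pm$ and $\cJ=0$.

In the first expression for $\cS_0$, the last two terms add up to a symmetric matrix. To symmetrize the first term, put
\[G^\pm=P^\pm-\cR\div P^\pm,\qquad N^\pm=G^\pm(\na z^\mp)^T,\qquad\cS=\cS_0-\tfrac12\sum_\pm\big(\hA^\mp G^\pm-\cR\div N^\pm\big).\]
Then $\cS$ is symmetric, and Lemma \ref{lem.cz} gives its estimate. We have $\div G^\pm=0$ and $G^\pm=O(La)$. Fix a sign and drop it from the notation. The corresponding correction is $(\hA G-N)+(N-\cR\div N)$. Both brackets are divergence-free, the first by \eqref{id1}, so \eqref{sym1} holds. By \eqref{id2},
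\[\na v:(\hA G-N)=\hA(\na v:G)-\div(G^TAv),\]
which has the form and size required in \eqref{sym2}.

For the second bracket, note that $N^{ij}=\pa_k(G^{ik}z^j)$ has zero mean. With $u=\Delta^{-1}\div N$ we therefore have $(N-\cR\div N)^{ij}=\pa_k\Pi^{ijk}$, where
\[\Pi^{ijk}=\Delta^{-1}(\pa_kN^{ij}-\pa_jN^{ik})+\de_{ij}u^k-\de_{ik}u^j\]
is antisymmetric in $j,k$. Replacing $\na\Delta^{-1}$ by $T_\ell$ splits $\Pi$ into pieces $\Pi_\ell$ with the same antisymmetry. From
\[N^{ij}=\pa_k\big(G^{ik}(z-z_\ell)^j\big)+G^{ik}\pa_kz_\ell^j\]
we get $\Pi_\ell=O(Lah_\ell)$ and $\na\Pi_\ell=O(Lah_\ell/\ell)$. With $v_\ell=\frac12(z_\ell^++z_\ell^-)$,
\[\pa_jv^i\,\pa_k\Pi_\ell^{ijk}=\pa_j\big((v-v_\ell)^i\pa_k\Pi_\ell^{ijk}\big)+\pa_k\big(\pa_jv_\ell^i\,\Pi_\ell^{ijk}\big).\]
Both currents are $O(Lah_\ell^2/\ell)=O(Lha/\tau)$, and the number of scales is $\lesssim L$.
\end{proof}

\subsection{An energy identity for deformations}
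A \emph{deformation} is a finite succession of time-one flows of vertical fields $Y$. Each $Y$ must be divergence-free in $(x,\theta)$ and satisfy $\av y=\div Z$ for a given antisymmetric $Z$ independent of $\theta$. Pushing $\hA^\pm$ forward gives commuting fields $\hA^\pm+W^\pm$, where $W^\pm$ is vertical and divergence-free. Let $w^\pm$ be the $x$-part of $W^\pm$, and set
\[w=\tfrac12(w^++w^-),\qquad\hat F=(\hA^\mp+W^\mp)(z^\pm+w^\pm),\qquad\mathcal C=\av{w^+\odot w^-}.\]
The two signs give the same $\hat F$. A dot denotes the derivative in the flow parameter. Starting from zero, define $\bP$ and $\Xi$ along the deformation by
\begin{equation}\label{PXi}
\dot P^\pm=\cL_\pm Z+\av{y\wedge w^\pm},\qquad\dot\Xi=\av{\det(w^+,w^-,y)}.
\end{equation}

\begin{lem}\label{lem.def}
We have $\av{w^\pm}=\div P^\pm$ and $\av{\hat F}=F+\div(\cS(\bP)+\mathcal C)$. Wherever $F+\na p=\div R$,
\begin{equation}\label{energyid}
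\na v:(\cS(\bP)+\mathcal C)-\av{w\cdot(\hat F+\na p)}=\sum_\pm\hA^\mp\cK_*^\pm+\div\cJ_*,
\end{equation}
where
\[\cK_*^\pm=\cK^\pm(\bP)-\tfrac14\av{|w^\pm|^2},\qquad\cJ_*=\cJ(\bP)-P^T\div R-\tfrac12\Xi\curl B-\tfrac14\sum_\pm\av{w^\mp|w^\pm|^2}.\]
\end{lem}

\begin{proof}
A divergence-free vertical field satisfies $\av{Yg}=\div\av{gy}$. Averaging $\dot W^\pm=[\hA^\pm+W^\pm,Y]$ therefore gives the first claim. Next,
\[\hat F-F=(\hA^\mp+W^\mp)w^\pm+w^\mp\cdot\na z^\pm.\]
Averaging over $\theta$ and over the two signs gives the second claim, by \eqref{sym1}. Multiplying by $\frac12w^\pm$ and summing gives
\begin{equation}\label{relative}
\av{w\cdot(\hat F-F)}=\tfrac14\sum_\pm\big(\hA^\mp\av{|w^\pm|^2}+\div\av{w^\mp|w^\pm|^2}\big)+\na v:\mathcal C+\tfrac12\na B:\av{w^+\wedge w^-}.
\end{equation}

Let $E=\cL_+P^--\cL_-P^+-\av{w^+\wedge w^-}$. We use the Leibniz rule and $[\hA^++W^+,\hA^-+W^-]=0$, keeping only the $x$-parts of the brackets. This yields
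\[\dot E=\big\langle[W^+,W^-]\wedge y+[W^-,Y]\wedge w^++[Y,W^+]\wedge w^-\big\rangle.\]
Taking the divergence in $k$ of the identity $\det(a,b,c)\epsilon_{ijk}=\sum_{\rm cyclic}(a\wedge b)^{ij}c^k$ shows that $\dot E^{ij}=\epsilon_{ijk}\pa_k\dot\Xi$. Hence $\na B:E=-\div(\Xi\curl B)$. Finally, $\na^2p:P=0$ implies
\[\na F:P+\av w\cdot\div R=\div(P^T\div R).\]
Combining these two identities with \eqref{sym2} and \eqref{relative} gives \eqref{energyid}.
\end{proof}

\section{The main inductive proposition}\label{sec.induct}

Let $\la_q=a^{b^q}$ and $\de_q=\la_q^{-2\beta}$. Given $d\in C_c^\infty(\T^3\times\R)$, let $d_q$ be its space-time mollification at scale $\la_q^{-1/2}$. We use a Gevrey kernel supported in the unit ball whose moments of orders $1,\dots,19$ vanish.

A \emph{subsolution at stage $q$} is a smooth tuple $(z_q^\pm,p_q,R_q,K_q^\pm,J_q)$ on $\T^3\times\R$. We require that $R_q$ be symmetric, that $\div z_q^\pm=0$ and $[A_q^+,A_q^-]=0$ everywhere, and that for $t\in[0,T]$
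\begin{equation}\label{relaxed}
\begin{cases}
F_q+\na p_q=\div R_q,\\
\na v_q:R_q=d_q+A_q^-K_q^++A_q^+K_q^-+\div J_q.
\end{cases}
\end{equation}
Let $X^{(q)}=(\la_q^{-1}\na,(\la_q\de_q^{1/2})^{-1}A_q^\pm)$. Let $\|g\|_{(q)}$ be the supremum of $|X^{(q)}_{i_1}\cdots X^{(q)}_{i_N}g|/(N!)^2$ over all points and all words, including the empty one. The inductive estimates are
\begin{gather}
|z_q^\pm|\le M-\de_q^{1/2},\qquad|B_q|\ge M^{-1}+\de_q^{1/2},\label{H1}\\
\|X^{(q)}_iz_q^\pm\|_{(q)}\le\de_q^{1/2},\qquad|z_q^\pm(x,t)-z_q^\pm(y,t)|\le(\de_q\la_q|x-y|)^{1/2},\label{H2}\\
\|R_q\|_{(q)}\le\de_{q+1},\qquad\|K_q^\pm\|_{(q)}\le\de_{q+1},\qquad\|J_q\|_{(q)}\le\de_{q+1}^{3/2}.\label{H3}
\end{gather}

\begin{prop}[Main inductive proposition]\label{prop.main}
Let $\frac14<\beta<\frac13$, $1<b<\min\{\frac1{3\beta},\frac{101}{100}\}$ and $M\ge1$. There are constants $a_0$ and $C_*$, depending only on these numbers, with the following property. Suppose that $a>a_0$, $0<T\le\la_0$ and $\|d\|_{C^{20}}\le1$. Then every subsolution at stage $q$ satisfying \eqref{H1}--\eqref{H3} gives rise to a subsolution at stage $q+1$ satisfying the corresponding estimates. The fields $z_{q+1}^\pm-z_q^\pm$ have zero spatial mean, and
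\begin{equation}\label{cauchy}
\|z_{q+1}^\pm-z_q^\pm\|_{C^0}+\la_{q+1}^{-1}\|z_{q+1}^\pm-z_q^\pm\|_{C^1_{x,t}}\le C_*\de_{q+1}^{1/2}.
\end{equation}
For $t_0\ge0$, the new subsolution on $\{t\le t_0\}$ depends only on the old one and on $d$ in $\{t\le t_0+\la_q^{-1/2}\}$.
\end{prop}

\subsection{Proof of the main theorems}
Fix $\beta>\max\{\gamma,\frac14\}$ and $b$ as in the proposition. Suppose that we have a subsolution at stage $0$ satisfying \eqref{H1}--\eqref{H3}. By \eqref{cauchy} and interpolation, $z_q^\pm$ converges in $C^\gamma_{x,t}$ to a limit $z^\pm$ with
\begin{equation}\label{close}
\|z^\pm-z_0^\pm\|_{C^\gamma}\lesssim\sum_{q\ge1}\la_q^{\gamma-\beta}.
\end{equation}
The right side tends to $0$ as $a\to\infty$. The errors $R_q$, $K_q^\pm$ and $J_q$ tend to zero uniformly. The pressures, normalized to have zero mean, converge in $C^0([0,T];L^2)$. The limit is thus a weak solution. Moreover, the expression \eqref{defect} for $(v_q,B_q,p_q)$ equals
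\[-v_q\cdot\div R_q=d_q+\pa_t(K_q^++K_q^-)+\div\big(K_q^+z_q^-+K_q^-z_q^++J_q-R_qv_q\big).\]
Hence $\mathcal D[v,B]=d$.

We start from fields $z_0^\pm$ which obey Gevrey bounds in $(x,t)$ independent of $a$, and from a stress with $\na v_0:R_0=0$. Let $\chi_T(t)$ be a cut-off equal to $1$ on $[0,T]$ and supported in $[-1,T+1]$. The second equation in \eqref{relaxed} holds with
\[J_0=-\na\Delta^{-1}d_0,\qquad K_0^+=-\frac{\chi_T(t)}{(2\pi)^3}\int_0^t\!\int_{\T^3}d_0,\qquad K_0^-=0.\]
The fields $\la_0^{1/10}X_i^{(0)}$ are combinations of $\la_0^{-1/2}\pa_{x,t}$ with uniformly Gevrey coefficients. For large $a$, Lemma \ref{lem.calc} therefore gives \eqref{H2}, together with
\begin{equation}\label{start}
\|J_0\|_{(0)}\lesssim\|d\|_{C^0},\qquad\|K_0^+\|_{(0)}\lesssim(1+T)\|d\|_{C^0}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Extend $d$ to a compactly supported function and let $S=\la_0^{2/3}$. We apply the proposition on $[0,ST]$, with $M=3$, to the function $S^{-3}d(x,t/S)$. With $c=\pi/(ST)$, take $p_0=0$ and
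\[B_0=(\sin x_3,\cos x_3,0),\qquad v_0=(\sin(x_3+ct),\cos(x_3+ct),0),\qquad R_0=2c\,v_0\odot e_3.\]
The induction equation holds, $F_0=\pa_tv_0=\div R_0$, and $\na v_0:R_0=c\,v_0\cdot\pa_3v_0=0$. The three norms in \eqref{H3} are $\lesssim S^{-1}$, $S^{-2}$ and $S^{-3}$, respectively. Since $\beta b<1/3$, we have $S\de_1\to\infty$ as $a\to\infty$. Thus all the hypotheses hold for large $a$.

Now $|B_0|=1$ and $\curl B_0=B_0$, while $\int v_0\cdot B_0=(2\pi)^3\cos ct$ changes sign on $[0,ST]$. By \eqref{close}, for large $a$ the limit has a nowhere vanishing magnetic field, positive magnetic helicity and non-constant cross helicity. The rescaled solution $(Sv(x,St),SB(x,St))$ has local dissipation $d$ on $[0,T]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.near}]
Choose a Gevrey function $\vartheta$ with values in the interval of existence, such that $\vartheta(t)=t$ on $[0,T]$ and $\vartheta'$ has compact support. The fields $v_0=\vartheta'(t)\bar v(x,\vartheta(t))$ and $B_0=\bar B(x,\vartheta(t))$ satisfy the induction equation on $\R$, and we take $R_0=0$. Fix $M$ large. Then fix $a$ so large that \eqref{close} gives the required closeness and $\sum_q\la_q^{-1/2}\le T/8$. By \eqref{start}, the estimates \eqref{H3} hold if $\eta'$ is small. The agreement for $t\le T/4$ follows from the last sentence of the proposition. Solutions with different local dissipations are distinct.
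\end{proof}

\subsection{Heuristic outline of the scheme}
This subsection is not used in the proofs, and it ignores small powers of $\la_q$. Write $\de=\de_{q+1}$ and $\nu=(\la_q/\la_{q+1})^{1/3}$. To reach the exponent $1/3$, we must reduce $R$ and $K^\pm$ from $\de$ to $\de\nu^2$, and $J$ from $\de^{3/2}$ to $\de^{3/2}\nu^3$.

\subsubsection{The Newton--Nash steps}
Plane waves of amplitude $\de^{1/2}$ and frequency $\la_{q+1}$ take turns in time, with frequency $\mu=\la_q\de^{1/2}/\nu$. Their quadratic and cubic means cancel the time averages of $R$ and $J$. A displacement of low spatial frequency absorbs the oscillating part of the stress. Switching the waves on and off costs a stress $\mu\de^{1/2}/\la_{q+1}=\de\nu^2$, as desired.

The switching also leaves an error of size $\mu\de$ in the energy balance. The part which oscillates in space would give a current $\mu\de/\la_{q+1}=\de^{3/2}\nu^2$, which is too large. We therefore let the waves travel relative to the fluid. That part then also oscillates along trajectories, and the whole error can be written as $A^-K^++A^+K^-$. The new $K^\pm$ are still of size $\de$, but they vary slowly along $A^\pm$.

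\subsubsection{The Alfv\'en step}
We realize $K^\pm$ as the energy of waves polarized along $B$ and travelling along $B$ at the Alfv\'en speed. Such pseudo-Alfv\'en waves nearly solve the linearized equation and hardly interact with each other. Energy can thus be moved freely between waves of different directions. Wherever a Nash wave is present, we align them with it, so that its shear does not distort them. Their frequency along $B$ is $\la_{q+1}\de^{1/2}$. Their own oscillating energy errors, of size $\mu\de$, can then be integrated along $A^\pm$. This leaves $K^\pm$ of size $\de\nu^2$.

\section{The Newton--Nash steps}\label{sec.nn}

\subsection{Parameters}
We drop the index $q$ from the subsolution, and we set $\la=\la_q$, $h=\de_q^{1/2}$ and $\de=\de_{q+1}$. The pair $z^\pm$ is regular at scale $(\la,h)$, so section \ref{sec.prelim} applies. Let
\[n=\la^\varepsilon,\qquad\La=\frac{\la_{q+1}}{n^2},\qquad\nu=\Big(\frac\la\La\Big)^{1/3},\qquad\mu=\frac{n\la\de^{1/2}}\nu,\qquad\omega=n\mu.\]
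Since $\nu=\la^{-(b-1-2\varepsilon)/3}$, the conditions on $\beta$ and $b$ allow us to fix $\varepsilon>0$ such that
\begin{equation}\label{par}
h\nu\le\de^{1/2}\le\nu^{10},\qquad n^{10}\nu\le1,\qquad n^4\de\nu^2\le\de_{q+2}.
\end{equation}
We will often use the consequences
\begin{equation}\label{par2}
\la\de^{1/2}\le\tau^{-1}\le\mu/n,\qquad\omega=n^2\nu^2\La\de^{1/2}.
\end{equation}
Implicit constants depend only on $\beta$, $b$ and $M$. We take $a_0$ so large that these constants, and fixed powers of $L$, are much smaller than $n^{1/4}$. A term which is $O(\la^{-10})$ is called \emph{negligible}. All fields are defined for $t\in\R$, but identities which rely on \eqref{relaxed} are asserted only for $t\in[0,T]$.

We perform $\Gamma=\lceil2(b-1)/\varepsilon\rceil$ steps. The stress after $m$ of them will have size $\ka_m=\de n^{-m/2}$. Note that $\ka_\Gamma\le\de\nu^3$.

\subsection{Adapted charts}

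\begin{lem}\label{lem.chart}
Let $c>0$ be small and $B_*=B(x_*,t_*)$. On the space-time cube of side $c\tau$ centered at $(x_*,t_*)$, there is a map $\Phi$ with values in $\R^3$ such that
\[A^\pm\Phi=\pm B_*,\qquad\na\Phi=O(1),\qquad|\na\Phi-\Id|\lesssim c.\]
\end{lem}

\begin{proof}
We work in a cube of side $\lesssim c\tau$, where $|B-B_*|\lesssim c$. Put
\[N=\frac{B_*}{|B_*|^2},\qquad Y=\frac{\tau B\cdot\na}{N\cdot B},\qquad\sigma_*=\frac{N\cdot(x-x_*)}\tau,\qquad g=\tau\frac{B_*-B}{N\cdot B}.\]
Then $Y\sigma_*=1$. Hence $\Phi_0=x+\int_0^{\sigma_*}g\circ e^{-\sigma Y}d\sigma$ satisfies $Y\Phi_0=Yx+g$, that is, $B\cdot\na\Phi_0=B_*$. We have $g=O(\tau)$, $|g|\lesssim c\tau$, $\na g=O(1)$ and $|\sigma_*|\lesssim c$. Apply Lemma \ref{lem.flow} to the transport equations for $g\circ e^{-\sigma Y}$ and for its gradient. This gives $\na\Phi_0=O(1)$ and $|\na\Phi_0-\Id|\lesssim c$.

Let $D=\frac12(A^++A^-)$, and let $\Phi$ be $\Phi_0\circ e^{\sigma\tau D}$ evaluated at $\sigma=(t_*-t)/\tau$. Then $D\Phi=0$. Since $D$ commutes with $B\cdot\na$, we also have $B\cdot\na\Phi=B_*$. A second application of Lemma \ref{lem.flow} gives the estimates.
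\end{proof}

\subsection{Localization and oscillation profiles}
Fix $c$ small, and choose $\ell\sim c\tau$ such that $2\pi/\ell$ is an even integer. Let $Q_j(r)$ be the open cube of half-side $r\ell$ centered at $\ell j\in\T^3\times\R$, where $j\in\Z^4$. Choose cut-offs $\chi_j\ge0$ supported in $Q_j(0.6)$ with $\sum_j\chi_j^2=1$ and $\chi_j=O(1)$. Let $\Phi_j$ be the chart of Lemma \ref{lem.chart} on $Q_j(2)$, and let $B_j$ be the value of $B$ at the center.

Consider indices $I=(m,j,i)$ with $0\le m<\Gamma$ and $1\le i\le12$. We call $m$ the \emph{level} of $I$. Let $\bar e_i$ be the vectors of Lemma \ref{lem.geo}. By a fixed rule, choose a unit vector $k_I$ orthogonal to $\bar e_i$ and $B_j$. Set
\[\phi_I=k_I\cdot\Phi_j,\qquad e_I=(\na\Phi_j)^{-1}\bar e_i.\]
In the coordinates $(\Phi_j,t)$, the fields $A^\pm$ and $e_I$ are constant. Hence
\begin{equation}\label{inv}
A^\pm\phi_I=0,\qquad[A^\pm,e_I]=0,\qquad e_I\cdot\na\phi_I=0.
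\end{equation}

Choose $192\,\Gamma$ disjoint open intervals of equal length in $\R/\Z$, one for each value of $(m,\,j\bmod2,\,i)$. Let $S_I$ be the interval assigned to $I$. The \emph{boxes} $Q_j(1)\times S_I$ are pairwise disjoint. The \emph{core} of a box is the closure of the product of $Q_j(0.7)$ and the middle third of $S_I$. Let $g_I(s)\ge0$ be translates of a single bump function, supported in these middle thirds, with $\overline{g_I^2}=1$. Put $\mathfrak g=\overline{g_I^3}$. Finally, let
\[\psi(\theta)=\cos\theta+\cos2\theta,\qquad\text{so that}\qquad\av\psi=0,\quad\av{\psi^2}=1,\quad\av{\psi^3}=\tfrac34.\]

Suppose that $U_I$ is the product of $\chi_jg_Ie_I$ with a function of $(x,t)$. Put $H_I=U_I\times\na\phi_I/|\na\phi_I|^2$, so that $\na\phi_I\times H_I=U_I$. The associated \emph{Nash field} is
\begin{equation}\label{nash}
\xi_I=\frac1\omega\Big(\pa_\theta^{-1}\psi\,U_I+\frac{\pa_\theta^{-2}\psi}\La\curl H_I\Big)\cdot\na+\frac{\pa_\theta^{-2}\psi}\omega(\na\phi_I\cdot\curl H_I)\,\pa_\theta.
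\end{equation}
It is divergence-free in $(x,\theta)$, it has zero mean in $\theta$, and it annihilates $\theta-\La\phi_I$.

\subsection{The averaged system after $m$ steps}
After $m$ steps we will have a deformation whose total map is $\Upsilon\circ e^\xi$. Here $\xi\in\cV(\nu)$ is a sum of Nash fields of levels less than $m$. The map $\Upsilon$ is a composition of $m$ flows of fields $\zeta\cdot\na\in\cV(\nu^2)$ independent of $\theta$. These maps move $x$ by $\lesssim\nu/\la\ll\tau$. Consequently, outside the cores of level less than $m$, the fields $W^\pm$ are independent of $\theta$ and have no $\theta$-component. On the box $I$ we put $\phi=\phi_I\circ\Upsilon^{-1}$. By \eqref{push}, $\na\phi=O(1)$ and $\frac12\le|\na\phi|\le2$.

For vectors $k\ne0$ and $g$, the symmetric matrix $\mathbf r(k)g=|k|^{-2}(2g\odot k-(g\cdot k)\Id)$ maps $k$ to $g$. Let $\mathsf I_\theta$ be the approximate inverse of $\hA^-$ which Lemma \ref{lem.inv} builds from $\omega^{-1}\pa_\theta^{-1}$. Each iteration in that lemma gains a factor $\mu/\omega=1/n$. Define
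\begin{equation}\label{Omega}
\tilde R_0=\La^{-1}\mathbf r(\na\phi)\pa_\theta^{-1}\hat F,\qquad\tilde K=\mathsf I_\theta\big(\pa_\theta w\cdot\pa_\theta^{-1}\hat F\big),\qquad\Omega=\av{\tilde R_0w}-\av{\tilde Kw^-}.
\end{equation}
These functions vanish outside the cores. The current $\Omega$ will arise in subsection \ref{ss.return} from the terms which oscillate in $\theta$, and we cancel it in advance.

\begin{prop}\label{prop.steps}
For $0\le m\le\Gamma$ there is a deformation as above with $W^\pm\in\cV(\la\de^{1/2})$ and $\bP=O(L\de/\mu)$. There are also functions independent of $\theta$,
\[\pi=O(L\de),\qquad\sR=O(\ka_m),\qquad\sK^\pm=O(\de),\qquad\sJ=O(\ka_m^{3/2}),\qquad\sJ^*=O(n^3\de^{3/2}\nu^3),\]
with $\sR$ symmetric, such that $\hat f=\hat F+\na(p+\pi)$ satisfies
\begin{gather}
\av{\hat f}=\div\sR,\label{M1}\\
\na v:\sR-\av{w\cdot\hat f}+\div\Omega=d_q+\sum_\pm\big(\hA^\mp\sK^\pm+\div(\sK^\pm\av{w^\mp})\big)+\div(\sJ+\sJ^*)+O(\la^{-10}).\label{M2}
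\end{gather}
\end{prop}

For $m=0$ this is \eqref{relaxed}, with the trivial deformation. In the next three subsections we pass from $m$ to $m+1$. We write $\inc$ for the change of a quantity, and we set
\[\ka=\ka_m,\qquad\mathfrak e=\ka^{3/2}/n+\de^{1/2}\nu\ka.\]
The bound on $\bP$ implies
\begin{equation}\label{meanw}
\av{w^\pm}=O(\de^{1/2}\nu).
\end{equation}

\subsection{The Nash perturbation}
Let $\varrho$ be a sufficiently large constant multiple of $\ka$. For $I$ of level $m$, use the functions $a_i$ of Lemma \ref{lem.geo} to define
\[U_I=\varrho^{1/2}\chi_jg_I\;a_i\Big((\na\Phi_j)^{-1},\ \Id-\frac{\overline\sR}\varrho,\ \frac{4\overline\sJ}{3\mathfrak g\varrho^{3/2}\sum_{j'}\chi_{j'}^3}\Big)e_I.\]
Let $U$ and $\xi'$ be the sums of the $U_I$ and of the $\xi_I$ of level $m$. The summands have disjoint supports. Hence $U=O(\ka^{1/2})$ and
\begin{equation}\label{cancel}
\overline{U\otimes U}=\varrho\Id-\overline\sR,\qquad\tfrac34\overline{|U|^2U}=\overline\sJ.
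\end{equation}
We continue the deformation by the flow of $Y=\Upsilon_*\xi'$. Since $\av y=0$, we take $Z=0$. The total map becomes $\Upsilon\circ e^{\xi+\xi'}$.

\begin{lem}\label{lem.nash}
This flow produces the changes
\begin{gather*}
\inc W^\pm\in\cV(\la\ka^{1/2}),\qquad\inc\bP=O(\ka/\omega),\qquad\inc\cK_*^\pm=O(\ka),\\
\inc\mathcal C=U\otimes U+O(\ka/n),\qquad\inc(\cJ_*+\Omega)=-\tfrac34|U|^2U+O(L^2\mathfrak e).
\end{gather*}
\end{lem}

\begin{proof}
Let $\eta=\la\ka^{1/2}/\omega\le\nu/n^2$. Then $\xi'\in\cV(\eta)$ and $Y-\xi'\in\cV(\nu^2\eta)$. Only the boxes of level $m$ are affected. There the old $w^\pm$ is independent of $\theta$, so it obeys \eqref{meanw}. By \eqref{push} and \eqref{duhamel}, at the value $\sigma$ of the flow parameter,
\begin{equation}\label{Wsigma}
W_\sigma^\pm-W^\pm_{\rm old}-\sigma[\hA^\pm,\xi']\in\cV\big((\nu^2+\eta)\la\ka^{1/2}\big).
\end{equation}
The dominant part of $\hA^\pm$ is $\omega\pa_\theta$. This gives the bound on $\inc W^\pm$, as well as
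\[\inc w^\pm=\psi U+O(\ka^{1/2}/n).\]

By \eqref{inv}, the $x$-parts of $\omega\xi_I$ and of $[\hA^\pm,\xi_I]$ are both multiples of $e_I$, up to $O(\nu^3\ka^{1/2})$. Also, $\av{y\wedge w_{\rm old}^\pm}=0$. Thus \eqref{PXi} and \eqref{Wsigma} give the improved bound
\[\inc\bP=O\big((\nu^2+\eta)\ka/\omega\big).\]
We have $h\nu^2\le\de^{1/2}\nu$, $h\eta\le\ka^{1/2}$ and $\omega\tau\ge n^2$. Hence Lemma \ref{lem.sym} gives $\cJ(\inc\bP)=O(L^2\mathfrak e)$. Similarly, $(\inc P)^T\div R=O(\la\de\ka/\omega)=O(\mathfrak e)$. The term $\det(w^+_{\rm old},w^-_{\rm old},y)$ has zero mean, so
\[\inc\Xi\,\curl B=O\big(\ka(\ka^{1/2}+\de^{1/2}\nu)/(\omega\tau)\big)=O(\mathfrak e).\]

In the quadratic and cubic means, the terms linear in $\inc w^\pm$ involve only $\av{\inc w^\pm}=O(\la\ka/\omega)$. This proves the claims on $\mathcal C$ and $\cK_*^\pm$. It also gives
\[\tfrac14\inc\sum_\pm\av{w^\mp|w^\pm|^2}=\tfrac38|U|^2U+O(\mathfrak e).\]

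It remains to compute $\Omega$ on the boxes of level $m$, where it vanished before. There $\pa_\theta^{-1}\hat F=\omega\psi U+O(\omega\ka^{1/2}/n)$. It follows that
\[\tilde K=\tfrac12(\psi^2-1)|U|^2+O(\ka/n),\qquad\av{\tilde Kw^-}=\tfrac38|U|^2U+O(\mathfrak e).\]
Since $\av{\tilde R_0}=0$, we also have $\av{\tilde R_0w}=O(\omega\ka/\La)=O(\mathfrak e)$.
\end{proof}

\subsection{The Newton perturbation}
By \eqref{cancel}, the symmetric tensor $G=\sR+U\otimes U-\varrho\Id$ has zero mean in $s$, and $G=O(\ka)$. Define
\[Z=-\mu^{-2}\pa_s^{-2}\Delta^{-1}\big(\na\div G-(\na\div G)^T\big),\qquad\zeta=\div Z,\qquad\pi'=-\Delta^{-1}\div\div G.\]
Then $Z=O(L\ka/\mu^2)$, $\pi'=O(L\ka)$ and $\mu^2\pa_s^2\zeta=-\div G-\na\pi'$. Consequently,
\begin{equation}\label{N}
N=G+\pi'\Id+\mu^2\pa_s^2\cR\div Z=O(L^2\ka)
\end{equation}
is symmetric, is divergence-free and has zero mean in $s$. We continue the deformation by the flow of $\zeta\cdot\na$. Write $\cL Z=(\cL_+Z,\cL_-Z)$.

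\begin{lem}\label{lem.newton}
We have $\zeta\cdot\na\in\cV(\nu^2)$, and its flow produces the changes
\begin{gather*}
\inc W^\pm\in\cV(L\la^2\ka/\mu),\qquad\inc\bP=\cL Z+O(\nu^2\ka/\mu),\qquad\inc\cK_*^\pm=O(\ka),\\
\inc\mathcal C=O(\nu\ka),\qquad\inc(\cJ_*+\Omega)=\cJ(\cL Z)+O(L^2\mathfrak e).
\end{gather*}
\end{lem}

\begin{proof}
We have $\zeta\cdot\na\in\cV(\eta)$ with $\eta=L\la^2\ka/\mu^2\le\nu^2$. As $\zeta$ is independent of $\theta$, we have $[\hA^\pm,\zeta\cdot\na]\in\cV(\mu\eta)$. The bound on $\inc W^\pm$ follows from \eqref{push} and \eqref{duhamel}. Thus
\[\inc w^\pm=O(\epsilon\de^{1/2}),\qquad\inc W^\pm\in\cV(\epsilon\la\de^{1/2}),\qquad\text{where }\epsilon=\nu\ka/\de,\]
and \eqref{meanw} persists along the flow. By \eqref{PXi}, $\inc P^\pm-\cL_\pm Z$ is an integral of $\zeta\wedge\av{w^\pm}$, which is $O(\nu^2\ka/\mu)$. Its contribution to $\cJ$ is $O(L^2h\nu^2\ka/n)=O(\mathfrak e)$. Moreover,
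\[(\inc P)^T\div R=O(L\la\de\ka/\mu)=O(\mathfrak e),\qquad\inc\Xi\,\curl B=O(\eta\de/(\la\tau))=O(\mathfrak e).\]

The remaining terms are multilinear in $w^\pm=O(\de^{1/2})$, $\hat F-F=O(\omega\de^{1/2})$ and $\mathbf r(\na\phi)=O(1)$. Each of these changes by at most $\epsilon$ times its size. Hence the quadratic means change by $O(\epsilon\de)$. Since $\omega/\La\le\de^{1/2}$, the cubic means and $\Omega$ change by $O(\epsilon\de^{3/2})=O(\mathfrak e)$.
\end{proof}

\subsection{The errors after step $m+1$}

\begin{proof}[Proof of Proposition \ref{prop.steps}]
Now let $\inc$ denote the change due to both flows. The required bounds on $W^\pm$ and $\bP$ follow from Lemmas \ref{lem.nash} and \ref{lem.newton}. We set $\inc\pi=\pi'$ and
\[\sR_{\rm new}=\sR+\cS(\inc\bP)+\inc\mathcal C+(\pi'-\varrho)\Id-N.\]
Then \eqref{M1} holds by Lemma \ref{lem.def}. By \eqref{N}, Lemma \ref{lem.sym} and $\mu\tau\ge n$,
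\[\sR_{\rm new}=\big(\cS(\inc\bP)-\mu^2\pa_s^2\cR\div Z\big)+\big(\inc\mathcal C-U\otimes U\big)=O(L^3\ka/n)=O(\ka_{m+1}).\]

By \eqref{energyid}, the left side of \eqref{M2} changes by
\[\sum_\pm\hA^\mp\inc\cK_*^\pm+\div\inc\big(\cJ_*+\Omega-\pi\av w\big)-\na v:N.\]
We collect its largest terms, together with the old current, in
\[g=\div\big(\sJ-\tfrac34|U|^2U+\cJ(\cL Z)\big)-\na v:N=O(L^3\ka/\tau).\]
This function has zero mean in $s$, by \eqref{cancel} and because $\overline Z=\overline N=0$. Lemma \ref{lem.inv}, applied with $\mu^{-1}\pa_s^{-1}$, gives $k=O(L^3\ka/n)$ such that $g-\hA^-k$ is negligible. Set $\inc\sK^+=\inc\cK_*^++k$ and $\inc\sK^-=\inc\cK_*^-$. Both are $O(\ka)$. Then \eqref{M2} holds with $\sJ$ replaced by
\[\sJ'=\inc(\cJ_*+\Omega)+\tfrac34|U|^2U-\cJ(\cL Z)-\inc\Big(\pi\av w+\sum_\pm\sK^\pm\av{w^\mp}\Big).\]
The two lemmas, \eqref{meanw} and $\inc\av{w^\pm}=O(\nu\ka\de^{-1/2})$ give $\sJ'=O(L^2\mathfrak e)$.

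If $\ka\ge n^2\de\nu^2$, then $\mathfrak e\le2\ka^{3/2}/n$, and we take $\sJ_{\rm new}=\sJ'=O(\ka_{m+1}^{3/2})$. Otherwise $\mathfrak e\le2n^2\de^{3/2}\nu^3$. In that case we add $\sJ'$ to $\sJ^*$ and take $\sJ_{\rm new}=0$.
\end{proof}

\subsection{Return to physical space}\label{ss.return}
From now on $m=\Gamma$. A \emph{two-scale function of size $a$} is a function $g=O(a)$ which is independent of $\theta$ outside the cores. Its realization is
\[g^\sharp(x,t)=g\big(x,t,\mu t,\La\phi(x,t,\mu t)+\omega t\big),\]
where the last argument is irrelevant outside the boxes. Set $z'^\pm=z^\pm+(w^\pm)^\sharp$ and $p'=p+\pi^\sharp$. We mark all associated quantities with a prime.

On the box $I$, the function $\theta-\La\phi_I-\omega t$ is annihilated by $\hA^\pm$ and by $\xi$. Therefore
\begin{equation}\label{graph}
(\hA^\pm+W^\pm)(\theta-\La\phi-\omega t)=0.
\end{equation}
With $\hat\na=\na+\La\na\phi\,\pa_\theta$, it follows that
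\begin{equation}\label{chain}
\na g^\sharp=(\hat\na g)^\sharp,\qquad A'^\pm g^\sharp=\big((\hA^\pm+W^\pm)g\big)^\sharp.
\end{equation}
On realizations, $\na$ thus multiplies the size by $\La$, and $A'^\pm$ multiplies it by $\omega$.

By \eqref{chain}, $A'^+z'^-=A'^-z'^+=\hat F^\sharp$, so the induction equation holds. Differentiating \eqref{graph} in $\theta$ shows that $\hat\na\cdot w^\pm$ is the divergence of $W^\pm$ in $(x,\theta)$. Hence $\div z'^\pm=0$. The field $(w^\pm-\av{w^\pm})^\sharp$ is divergence-free and supported in disjoint cubes, and $\av{w^\pm}=\div P^\pm$. Thus $z'^\pm-z^\pm$ has zero mean.

By \eqref{par}, $\na z'^\pm$ is the realization of a function of size $\La\de^{1/2}$. Likewise, $A'^+z'^\pm$ and $A'^-z'^\pm$ have size $\La\de$. Let $O'$ refer to the frame
\[X'=\big((n\La)^{-1}\na,\ (n\La\de^{1/2})^{-1}A'^\pm\big).\]
By \eqref{chain} and a change of frame, a two-scale function of size $a$ has a realization which is $O'(a)$. Also,
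\begin{equation}\label{half}
|z'^\pm(x,t)-z'^\pm(y,t)|\lesssim(\de\La|x-y|)^{1/2}.
\end{equation}
So $z'^\pm$ is regular at scale $(n\La,\de^{1/2})$.

\begin{prop}\label{prop.mid}
There are $R'$, $K'^\pm$ and $J'$, with $R'$ symmetric, such that
\[F'+\na p'=\div R',\qquad\na v':R'=d_q+\sum_\pm A'^\mp K'^\pm+\div J'+O'(\la^{-10}).\]
Up to $O'(\la^{-20})$, the stress $R'$ is the realization of a two-scale function of size $n^2\de\nu^2$. The $K'^\pm$ are realizations of two-scale functions of size $\de$, and $J'=O'(n^3\de^{3/2}\nu^3)$.
\end{prop}

\begin{proof}
We apply Lemma \ref{lem.inv} to the divergence $\hat\na\cdot{}$ and to $\La^{-1}\mathbf r(\na\phi)\pa_\theta^{-1}$, with gain $\nu^3$. This gives a symmetric two-scale tensor $\tilde R=\tilde R_0+O(n^2\de\nu^5)$ of size $n^2\de\nu^2$ such that
\[\av{\tilde R}=0,\qquad\hat\na\cdot\tilde R=\hat f-\av{\hat f}+O(\la^{-25}).\]
Since $F'+\na p'$ has zero mean, so does the realization of the remainder. Applying $\cR$ to it, we obtain $R'=(\sR+\tilde R)^\sharp+O'(\la^{-20})$.

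Up to a negligible term, $\na v':R'$ is the realization of $\mathcal H=(\na v+\hat\na w):(\sR+\tilde R)$. Integration by parts gives
\[\av{\mathcal H}=\na v:\sR-\av{w\cdot\hat f}+\div\big(\sR\av w+\av{\tilde Rw}\big)+O(\la^{-10}).\]
We have $\La(\pa_\theta w\otimes\na\phi):\tilde R_0=\pa_\theta w\cdot\pa_\theta^{-1}\hat F$. Because $\sR=O(\de\nu^3)$, all other terms of $\mathcal H$ are $O(\la\de^{3/2})$. Hence
\[\mathcal H-\av{\mathcal H}=\hA^-\tilde K+O(\la\de^{3/2}),\qquad\tilde K=O(\de).\]

Put $K'^+=\sK^++\tilde K$ and $K'^-=\sK^-$. The functions $W^\mp K'^\pm$ are $O(\la\de^{3/2})$, and their means are $\div\av{K'^\pm w^\mp}$. Using \eqref{Omega} and \eqref{M2}, we conclude that
\[\mathcal H=d_q+\sum_\pm(\hA^\mp+W^\mp)K'^\pm+\div\big(\sJ+\sJ^*+\sR\av w+\av{(\tilde R-\tilde R_0)w}\big)+g+O(\la^{-10}),\]
where $g$ is a two-scale function of size $\la\de^{3/2}$ with $\av g=0$. The displayed current is $O(n^3\de^{3/2}\nu^3)$. Finally, apply Lemma \ref{lem.inv} with $\La^{-1}|\na\phi|^{-2}\na\phi\,\pa_\theta^{-1}$. Up to a negligible term, it writes $g^\sharp$ as the divergence of a current of size $\la\de^{3/2}/\La=\de^{3/2}\nu^3$.
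\end{proof}

\section{The Alfv\'en step}\label{sec.alfven}

It remains to reduce $K'^\pm$. In this section we identify two-scale functions with their realizations, and $\na$ is the physical gradient.

\subsection{Phases}
Choose functions $\varrho_I(x,t,s)=O(1)$, supported in the box $I$ and equal to $\pi/2$ near its core. Consider the family of cut-offs
\[\{\sin\varrho_I\}_I\ \cup\ \Big\{\chi_j\cos\Big(\sum_I\varrho_I\Big)\Big\}_j.\]
Their squares sum to $1$. They split into $17$ subfamilies, each with disjoint supports. Near each core, one of them equals $1$ and the others vanish.

Let $\rho$ be one of these cut-offs, and let $j$ be the index of its cube. If $\rho=\sin\varrho_I$, put $\phi=\phi_I\circ\Upsilon^{-1}$, as before. Otherwise put $\phi=\phi_{(0,j,1)}\circ\Upsilon^{-1}$. In both cases let
\[l=\big(|B_j|^{-2}B_j\cdot\Phi_j\big)\circ(\Upsilon\circ e^\xi)^{-1}.\]
On the support of $\rho$ we have $A'^\pm l=\pm1$. By \eqref{push}, $\na l$ is a two-scale function of size $\La\nu/\la=\nu^{-2}$. The function $\La A'^\pm\phi$ has size $\la\de^{1/2}$: by \eqref{graph} it is the $\theta$-component of $W^\pm$ on the cores, and it vanishes elsewhere.

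The waves of this section are indexed by $\alpha=(\rho,\iota,\varsigma)$, where $\iota$ and $\varsigma$ are signs. We call $\iota$ the \emph{type} of $\alpha$. Assign distinct numbers $m_\alpha\in\{10,10^2,\dots,10^{68}\}$ to the $68$ combinations of subfamily and signs, and define
\[\Psi_\alpha=m_\alpha\Big(n\La\phi+\tfrac12n\La\de^{1/2}(t+\iota l)+\varsigma\omega t\Big).\]
With two-scale errors, we have
\begin{equation}\label{phase}
\begin{gathered}
\na\Psi_\alpha=m_\alpha n\La\big(\na\phi+O(\nu^8)\big),\\
A'^\iota\Psi_\alpha=m_\alpha n\La\de^{1/2}+O(\omega),\qquad A'^{-\iota}\Psi_\alpha=\varsigma m_\alpha\omega+O(\nu\omega).
\end{gathered}
\end{equation}

A \emph{wave of size $a$} is a sum, with bounded overlap, of terms $\operatorname{Re}(ge^{i\Psi})$. Here $\Psi$ is one of $\Psi_\alpha$, $2\Psi_\alpha$ or $\Psi_\alpha\pm\Psi_{\alpha'}$ with $\alpha\ne\alpha'$. The amplitude $g$ is a two-scale function of size $a$, supported in the supports of the cut-offs involved. Such a wave is $O'(a)$. The operator $\na$ multiplies its size by $n\La$, and $A'^\pm$ multiplies it by $n\La\de^{1/2}$.

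\begin{lem}\label{lem.waves}
Let $a\le\la^2$. The following statements hold up to errors $O'(\la^{-20})$.
\begin{enumerate}
\item[(i)] A vector wave of size $a$ is the divergence of a symmetric wave of size $a/(n\La)$.
\item[(ii)] A scalar wave of size $a$ equals $\sum_\pm A'^\mp k^\pm$ with $k^\pm=O'(a/(n\La\de^{1/2}))$.
\end{enumerate}
\end{lem}

\begin{proof}
Distinct overlapping indices have multipliers which differ by a factor of at least $10$. By \eqref{phase}, each phase therefore satisfies $|\na\Psi|\sim n\La$, and $|A'^\iota\Psi|\sim n\La\de^{1/2}$ for some sign $\iota$. For (i), apply Lemma \ref{lem.inv} to the amplitudes with $g\mapsto-i\,\mathbf r(\na\Psi)g$. The gain is $1/n$. For (ii), use $g\mapsto g/(iA'^\iota\Psi)$. The gain is $\omega/(n\La\de^{1/2})=n\nu^2$.
\end{proof}

\subsection{Construction of the perturbation}
Fix a constant $C_0$ with $K'^\pm+C_0\de\ge\de$.

\begin{lem}\label{lem.amp}
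There are real two-scale functions $c_\alpha$ of size $\de^{1/2}$ such that, for every $\rho$ and $\iota$,
\begin{align}
\sum_\varsigma\Big(c_\alpha^2+\frac{(\pa_\theta c_\alpha)^2}{m_\alpha^2n^2}\Big)&=\frac{8(K'^\iota+C_0\de)}{|B'|^2}+O(\de\nu^3),\label{amp1}\\
\sum_\varsigma\Big(\varsigma c_\alpha^2+\frac{\pa_\theta c_\alpha\,\hA^{-\iota}c_\alpha}{m_\alpha^2n\omega}\Big)&=O(\de\nu^3).\label{amp2}
\end{align}
\end{lem}

\begin{proof}
Let $k$ be the main term on the right of \eqref{amp1}. Then $k=O(\de)$ and $k\gtrsim\de$. Adding and subtracting the two equations, without their error terms, gives a system
\[c_\varsigma=\big(k/2+n^{-1}\mathcal Q_\varsigma(c_+,c_-)\big)^{1/2}.\]
Here $\mathcal Q_\varsigma$ is a quadratic form in the first frame derivatives of $c_\pm$, with bounded constant coefficients. We iterate this map, starting from $c_\pm=(k/2)^{1/2}$. By induction, the iterates are two-scale functions of size $\de^{1/2}$, and the $j$-th difference is $O(n^{-j}\de^{1/2})$. We stop after $\Gamma$ iterations.
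\end{proof}

Write $N_\alpha=\La^{-1}|\na\phi|^{-2}\na\phi$ and define
\[V=-\sum_\alpha\frac{\rho c_\alpha\cos\Psi_\alpha}{m_\alpha^2n^2\La\de^{1/2}}N_\alpha,\qquad\vartheta=\div V,\qquad y=\div(B'\wedge V)=\vartheta B'-[B',V].\]
The waves $V$, $\vartheta$ and $[B',V]$ have sizes $(n\La)^{-2}$, $(n\La)^{-1}$ and $\de^{1/2}(n\La)^{-1}$, respectively. We define the new fields by
\[A_{q+1}^\pm=e^{y\cdot\na}_*A'^\pm,\qquad p_{q+1}=p'.\]
This is a deformation of the regular pair $z'^\pm$, with $Z=B'\wedge V$ and without the variables $s$ and $\theta$. From now on, $w^\pm$, $w$, $\bP$, $\Xi$, $\cL_\pm$, $\cS$, $\cK^\pm$ and $\cJ$ refer to this deformation and this pair. In particular, $z_{q+1}^\pm=z'^\pm+w^\pm$.

The leading terms will be expressed through
\begin{align*}
u_\alpha&=\rho\Big(c_\alpha\cos\Psi_\alpha+\frac{\pa_\theta c_\alpha}{m_\alpha n}\sin\Psi_\alpha\Big),&u^\iota&=\sum_{\alpha\text{ of type }\iota}u_\alpha,\\
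Q_\alpha&=\Big(\frac{\varsigma\omega\rho c_\alpha}n\cos\Psi_\alpha+\frac{\hA^{-\iota}(\rho c_\alpha)}{m_\alpha n}\sin\Psi_\alpha\Big)N_\alpha,&Q&=\sum_\alpha Q_\alpha.
\end{align*}
These are waves of sizes $\de^{1/2}$ and $n\de\nu^2$, respectively.

\begin{lem}\label{lem.lead}
The difference $A'^\pm\vartheta-u^\pm$ is a wave of size $n\nu^2\de^{1/2}$. The difference $A'^+A'^-\vartheta-\div Q$ is a wave of size $\nu\omega\de^{1/2}$.
\end{lem}

\begin{proof}
Consider $ge^{i\Psi_\alpha}$ with $g$ of size $a$. By \eqref{chain} and \eqref{phase}, the relevant operators act on the amplitude as follows:
\begin{align*}
\div(\,\cdot\,N_\alpha):&\quad g\mapsto(\pa_\theta+im_\alpha n)g+O(\nu^3a),\\
A'^\iota:&\quad g\mapsto im_\alpha n\La\de^{1/2}g+O(\omega a),\\
A'^{-\iota}:&\quad g\mapsto(\hA^{-\iota}+i\varsigma m_\alpha\omega)g+O(\nu\omega a).
\end{align*}
The three leading operators commute. The first two turn the scalar amplitude of $V$ into $(\pa_\theta+im_\alpha n)g_\alpha$, where $g_\alpha=-i\rho c_\alpha/(m_\alpha n)$. This is the amplitude of $u_\alpha$. The relative error is $\omega/(n\La\de^{1/2})=n\nu^2$, and the terms of the opposite type are smaller by the same factor. This proves the first claim. The scalar amplitude of $Q_\alpha$ is $(\hA^{-\iota}+i\varsigma m_\alpha\omega)g_\alpha$, which proves the second.
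\end{proof}

Let $w_1^\pm=[A'^\pm,y]$ be the linear part of $w^\pm$, and let $w_1=\frac12(w_1^++w_1^-)$. Since $[A'^\pm,B']=0$, the difference $w_1^\pm-(A'^\pm\vartheta)B'$ is a wave of size $\de$. Derivatives along $B'$ cost only $n\La\de^{1/2}$, so $[w_1^\pm,y]=O'(\de)$. By \eqref{push} and \eqref{duhamel}, at the value $\sigma$ of the flow parameter,
\begin{equation}\label{wnew}
w_\sigma^\pm=\sigma w_1^\pm+O'(\de)=\sigma\big(u^\pm+O'(n\nu^2\de^{1/2})\big)B'+O'(\de).
\end{equation}
Thus $y$ and $w^\pm_\sigma$ are parallel to $B'$ up to a relative error $\de^{1/2}$. For $P_2^\pm=P^\pm-\cL_\pm Z$, formula \eqref{PXi} now gives
\begin{equation}\label{P2}
\bP_2=O'\big(\de/(n\La)\big),\qquad\Xi=O'\big(\de^{3/2}/(n\La)\big).
\end{equation}
By Lemma \ref{lem.sym},
\begin{equation}\label{SP2}
\cS(\bP_2)=O'(L^2\de^{3/2}),\qquad\cK^\pm(\bP_2)=O'(L\de^{3/2}),\qquad\cJ(\bP_2)=O'(L^2\de^2).
\end{equation}

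\subsection{The new stress}
Lemma \ref{lem.def} gives
\[F_{q+1}-F'=F_1+\div\big(\cS(\bP_2)+w^+\odot w^-\big),\qquad F_1=\tfrac12\sum_\pm\big(A'^\mp w_1^\pm+w_1^\pm\cdot\na z'^\mp\big).\]
Let $G=u^+u^-B'\otimes B'$. Both $F_1-(A'^+A'^-\vartheta)B'$ and $\div G=B'\cdot\na(u^+u^-B')$ are waves of size $n\La\de^{3/2}$. So is $\div(2B'\odot Q)-(\div Q)B'$. By Lemma \ref{lem.lead}, it follows that
\[F_1+\div G-\div(2B'\odot Q)\]
is a wave of size $\nu\omega\de^{1/2}$. It has zero mean, by \eqref{sym1}. Lemma \ref{lem.waves}(i) and the operator $\cR$ write it as $\div(S_0+S_1)$. Here $S_0$ is a symmetric wave of size $n\de\nu^3$, and $S_1=O'(\la^{-20})$ is symmetric. We set
\begin{equation}\label{Rnew}
R_{q+1}=R'+2B'\odot Q+S_0+S_1+\cS(\bP_2)+(w^+\odot w^--G).
\end{equation}
Then the first equation of \eqref{relaxed} holds at stage $q+1$. By \eqref{wnew}, the last bracket equals $O'(n\de\nu^2)B'\otimes B'+O'(\de^{3/2})$. Consequently, for some scalar $g=O'(n\de\nu^2)$,
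\begin{equation}\label{RB}
R_{q+1}=O'(n^2\de\nu^2),\qquad R_{q+1}B'=R'B'+|B'|^2Q+gB'+O'(n\de\nu^3).
\end{equation}

\subsection{The new energy balance}
We write $g_1\simeq g_2$ if
\[g_1-g_2=\sum_\pm A'^\mp k^\pm+\div j+O'(\la^{-10}),\qquad k^\pm=O'(n^3\de\nu^2),\quad j=O'(n^3\de^{3/2}\nu^3).\]
Two kinds of terms are $\simeq0$:
\begin{enumerate}
\item[(a)] scalar waves of size $n^2\omega\de$, by Lemma \ref{lem.waves}(ii) and \eqref{par2};
\item[(b)] terms $\div(gB')=\frac12(A'^+-A'^-)g$ with $g=O'(\de^{3/2})$.
\end{enumerate}

\begin{lem}\label{lem.energy}
We have $\na v_{q+1}:R_{q+1}\simeq d_q$.
\end{lem}

\begin{proof}
We begin with
\[\na v_{q+1}:R_{q+1}-\na v':R'=\na v':(R_{q+1}-R')+\div(R_{q+1}w)-w\cdot(F_{q+1}+\na p').\]
Take the identity \eqref{energyid} at the end of the flow, and subtract its derivative at $\sigma=0$. This replaces $\bP$ by $\bP_2$ and adds $w_1\cdot\div R'$ to the left side. By \eqref{P2} and \eqref{SP2}, the terms on the right side which contain $\bP_2$ or $\Xi$ are $\simeq0$. So is the cubic term, by \eqref{wnew} and (b). Using \eqref{Rnew}, we obtain
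\begin{equation}\label{balance}
\begin{split}
\na v_{q+1}:R_{q+1}-\na v':R'\simeq{}&\big[\na v':(2B'\odot Q+S_0-G)-w_1\cdot\div R'\big]\\
&-\tfrac14\sum_\pm A'^\mp|w^\pm|^2+\div(R_{q+1}w).
\end{split}
\end{equation}

\emph{The bracket.} The term $\na v':G=u^+u^-B'\cdot(B'\cdot\na v')$ is a wave of size $\La\de^2$. Up to a negligible error, the other terms are waves of size $\omega\de$. The bracket is therefore $\simeq0$ by (a).

\emph{The quadratic term.} By \eqref{wnew}, $|w^\iota|^2=|B'|^2(u^\iota)^2+O'(n\de\nu^2)$. We expand the square and use \eqref{amp1} together with $\sum\rho^2=1$. This gives
\[\tfrac14|w^\iota|^2=K'^\iota+C_0\de+E^\iota+O'(n\de\nu^2),\]
where $E^\iota$ is a wave of size $\de$ containing only phases of type $\iota$. By \eqref{phase}, $A'^{-\iota}E^\iota$ is a wave of size $\omega\de$. Hence
\[\tfrac14\sum_\pm A'^\mp|w^\pm|^2\simeq\sum_\pm A'^\mp K'^\pm.\]

\emph{The current.} By \eqref{wnew}, \eqref{RB} and (b),
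\[\div(R_{q+1}w)\simeq\tfrac12\div\big((u^++u^-)(R'B'+|B'|^2Q)\big).\]
Up to $O'(\la^{-20})$, the vector field on the right is a wave of size $n^2\de^{3/2}\nu^2$ plus the non-oscillating parts of the products $|B'|^2u_\alpha Q_\alpha$. The divergence of the wave is covered by (a). Since $\rho$ is locally constant wherever $\pa_\theta c_\alpha\ne0$, the non-oscillating part equals
\[\frac{\omega|B'|^2}{2n}\sum_{\rho,\iota}\rho^2N_\alpha\sum_\varsigma\Big(\varsigma c_\alpha^2+\frac{\pa_\theta c_\alpha\,\hA^{-\iota}c_\alpha}{m_\alpha^2n\omega}\Big).\]
Here we used that $N_\alpha$ depends only on $\rho$. By \eqref{amp2}, this expression is $O'(n\de^{3/2}\nu^5)$. Thus $\div(R_{q+1}w)\simeq0$.

The right side of \eqref{balance} is therefore $\simeq-\sum_\pm A'^\mp K'^\pm$. Proposition \ref{prop.mid} completes the proof.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{prop.main}]
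By Taylor's formula and the vanishing moments, $d_{q+1}-d_q$ is of size $\la^{-10}$ with respect to the frame $\la_{q+1}^{-1/2}\pa_{x,t}$. As $\la_{q+1}^{1/2}\le n\La\de^{1/2}$, it is also $O'(\la^{-10})$. Lemma \ref{lem.energy} thus gives
\[\na v_{q+1}:R_{q+1}=d_{q+1}+\sum_\pm A'^\mp k^\pm+\div j+e,\qquad e=O'(\la^{-10}),\]
with $k^\pm$ and $j$ as in the definition of $\simeq$. Let $e_0(t)$ be the spatial mean of $e$. Its time derivatives are the means of the functions $(A'^+)^Ne$, so $e_0=O'(\la^{-10})$. On $[0,T]$,
\[e=\div\na\Delta^{-1}e+A'^-\Big(\chi_T\int_0^te_0\Big).\]
Since $T\le\la$, both terms can be absorbed in $j$ and $k^+$.

Next we pass to the new derivatives, using $A'^\mp k^\pm=A_{q+1}^\mp k^\pm-\div(k^\pm w^\mp)$. By \eqref{wnew},
\[k^\pm w^\mp=gB'+O'(n^3\de^2\nu^2)=gB_{q+1}+O'(n^3\de^2\nu^2),\qquad g=O'(n^3\de^{3/2}\nu^2).\]
Moreover, $\div(gB_{q+1})=\frac12(A_{q+1}^+-A_{q+1}^-)g$. This gives the second equation of \eqref{relaxed} at stage $q+1$, with
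\begin{equation}\label{final}
R_{q+1},\ K_{q+1}^\pm=O'(n^3\de\nu^2),\qquad J_{q+1}=O'(n^3\de^{3/2}\nu^3).
\end{equation}

We have $z_{q+1}^\pm-z_q^\pm=O'(\de^{1/2})$ and $X_i'z_{q+1}^\pm=O'(\de^{1/2})$. The first bound gives \eqref{cauchy} and \eqref{H1}. Together with \eqref{half} and $\la_{q+1}=n^2\La$, it also gives the H\"older bound in \eqref{H2}. The increments of both steps have zero mean.

The fields $nX_i^{(q+1)}$ are combinations of the $X_i'$ with coefficients $O'(1)$. Hence $g=O'(a)$ implies
\[|X^{(q+1)}_{i_1}\cdots X^{(q+1)}_{i_N}g|\le Ca\,(C/n)^N(N!)^2.\]
Since $n>C$, this yields $\|g\|_{(q+1)}\le Ca$. Thus \eqref{H3} follows from \eqref{final} and \eqref{par}. In the first bound of \eqref{H2}, the additional derivative provides a factor $1/n$, which absorbs the constant.

Finally, all constants and cut-offs were fixed independently of the subsolution and of $d$. Only three operations are not local in time: the construction of the charts, the mollification of $d$, and integration from $t=0$. The first two look ahead by at most $\la^{-1/2}$. The third does not look ahead for $t\ge0$. This proves the last assertion.
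\end{proof}

\appendix

\section{Gevrey calculus and transport estimates}\label{app.gevrey}

The following are versions, for frames, of classical majorant estimates. A frame $X=(X_1,\dots,X_k)$ is \emph{closed} if $[X_i,X_j]=\sum_lc_{ij}^lX_l$ with $c_{ij}^l=O_X(1)$. For a word $\mathbf i$, we denote by $X_{\mathbf i}$ the corresponding product and by $|\mathbf i|$ its length.

\begin{lem}\label{lem.calc}
The following statements hold pointwise.
\begin{enumerate}
\item[(i)] If $f=O_X(a)$ and $g=O_X(a')$, then $fg=O_X(aa')$ and $X_if=O_X(a)$.
\item[(ii)] Let $X_i'=m_{i0}+\sum_jm_{ij}X_j$ with $m_{ij}=O_X(1)$. If $f=O_X(a)$, then $f=O_{X'}(a)$.
\item[(iii)] If $f(p,u)=O_{(X,\pa_u)}(a)$ at $u=g(p)$, and $X_ig=O_X(1)$, then $f(p,g(p))=O_X(a)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from the Leibniz rule and $(N+1)!\le2^NN!$. For (ii), we show by induction on $|\mathbf j|$ that
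\[|X_{\mathbf i}X'_{\mathbf j}f|\le aC(2C)^{|\mathbf i|}C_1^{|\mathbf j|}\big((|\mathbf i|+|\mathbf j|)!\big)^2,\qquad C_1=4(k+1)C^2.\]
In the inductive step, expand the first letter of $X'_{\mathbf j}$ and apply the Leibniz rule. Then use
\[\binom Nl(l!)^2((N'-l)!)^2\le(N'!)^2\quad(l\le N\le N'),\qquad\sum_{l\ge0}2^{-l}=2.\]
Part (iii) follows from (ii), applied to the fields $X_i+(X_ig)\cdot\pa_u$.
\end{proof}

\begin{lem}\label{lem.flow}
Let $X$ be closed, let $Y=\sum_iy_iX_i$ with $y_i=O_X(1)$, and let $\mathsf M=O_X(1)$ be a matrix. Suppose that
\[\pa_\sigma g=Yg+\mathsf Mg,\qquad g|_{\sigma=0}=O_X(a).\]
Then $g=O_{(X,\pa_\sigma)}(a)$ for $|\sigma|\le1$. The bound at a point uses the hypotheses only along the characteristic through that point.
\end{lem}

\begin{proof}
We may assume $\sigma\ge0$. Let $b_N(\sigma)=\max_{|\mathbf i|=N}|X_{\mathbf i}g|/(N!)^2$, evaluated along the characteristic. Write $[X_i,Y]=\sum_jd_{ij}X_j$ with $d_{ij}=O_X(1)$. In $[X_{\mathbf i},Y]g$, exactly $\binom N{l+1}$ groups of terms have $l$ derivatives on $d_{ij}$ and $N-l$ derivatives on $g$. Since $\binom N{l+1}\le N\binom Nl$, there is a constant $C$ such that
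\[b_N(\sigma)\le aC^{N+1}+C(N+1)\int_0^\sigma\sum_{l=0}^NC^lb_{N-l}(\sigma')\,d\sigma'.\]
The functions $2aC(2C)^Ne^{8C(N+1)\sigma}$ form a strict supersolution of this system, so they bound $b_N$. For the derivatives in $\sigma$, use $\pa_\sigma^jg=(Y+\mathsf M)^jg$ and Lemma \ref{lem.calc}(ii).
\end{proof}

The lemma applies to $g\circ e^{\sigma Y}$ with $\mathsf M=0$. It also applies to the normalized components of $V_\sigma=e^{\sigma Y}_*V$, which solves $\pa_\sigma V_\sigma=-[Y,V_\sigma]$. Integrating $(Yg)\circ e^{\sigma Y}$ and $e^{\sigma Y}_*[V,Y]$ in $\sigma$ gives \eqref{push}.

\section{Tools of convex integration}

\subsection{A geometric lemma}
Let $\bar e_1,\dots,\bar e_6$ be the vectors $(e_k\pm e_l)/\sqrt2$ with $k<l$, where $e_1,e_2,e_3$ is the standard basis. Put $\bar e_{i+6}=-\bar e_i$.

\begin{lem}\label{lem.geo}
There are real-analytic functions $a_i(G,S,J)$, $1\le i\le12$, defined for a matrix $G$, a symmetric matrix $S$ and a vector $J$ near $(\Id,\Id,0)$, such that
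\[\sum_ia_i^2\,G\bar e_i\otimes G\bar e_i=S,\qquad\sum_ia_i^3\,|G\bar e_i|^2G\bar e_i=J.\]
\end{lem}

\begin{proof}
At $(\Id,\Id,0)$, the values $a_i=1/2$ solve both equations. The derivative with respect to $(a_i)$ is surjective there. Indeed, variations with $\dot a_{i+6}=\dot a_i$ produce all symmetric matrices, and those with $\dot a_{i+6}=-\dot a_i$ produce all vectors. The analytic implicit function theorem applies.
\end{proof}

\subsection{Approximate inverses}

\begin{lem}\label{lem.inv}
Let $n=\la^\varepsilon$, and let $\mathsf D$ and $\mathsf I_0$ be linear operators. Suppose that for every $g$ in a given linear class with $g=O(a)$, we have $\mathsf I_0g=O(\varkappa a)$. Suppose also that $g-\mathsf D\mathsf I_0g$ belongs to the class and is $O(\epsilon a)$, where the gain satisfies $\epsilon\le1/n$. Then there is a linear operator $\mathsf I$ with
\[\mathsf Ig=\mathsf I_0g+O(\epsilon\varkappa a),\qquad\mathsf D\mathsf Ig=g+O(\la^{-30}a).\]
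\end{lem}

\begin{proof}
Take $\mathsf I=\mathsf I_0\sum_{0\le j\le30/\varepsilon}(\Id-\mathsf D\mathsf I_0)^j$.
\end{proof}

\end{document}
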